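\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Blow-up for the mass-critical NLS on manifolds]{Finite-time blow-up for the mass-critical nonlinear Schr\"odinger equation on Riemannian manifolds without symmetry}
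\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing mass-critical equation
\[
 i\partial_tu+\Delta_gu+|u|^{4/d}u=0
\]
on a $d$-dimensional Riemannian manifold of bounded geometry, for instance the cubic equation on an arbitrary closed surface. On $\R^d$, negative energy forces finite-time blow-up. On curved spaces, criteria of this type have required a special metric together with symmetry or decay of the data.

We prove that every $H^1$ solution whose energy lies below a level determined by its mass and by the geometry has finite lifespan in both time directions. Neither the metric nor the solution needs any symmetry, and there is no condition on the sign of the curvature or on trapping. On a closed manifold we also show that every finite-time blow-up solution concentrates at least the ground state mass at a fixed point. The energy criterion is false for the quintic equation on the two-sphere.

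The proof uses a virial field that follows the mass at all scales. Curvature prevents gradient fields from having the required accuracy, and we correct them by non-gradient fields attached to local centers of mass. The resulting virial satisfies a Riccati inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a complete connected Riemannian manifold without boundary, of dimension $d\ge2$. This paper concerns the equation
\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta_gu+|u|^{4/d}u=0,\qquad (t,x)\in I\times N,
\end{equation}
where $I$ is an open interval. With $q=2+\frac4d$, its mass and energy are
\[
 M(u)=\int_N|u|^2,\qquad E(u)=\frac12\int_N|\nabla u|^2-\frac1q\int_N|u|^q .
\]
We call $(N,g)$ \emph{$L$-regular} if
\[
 \operatorname{inj}(N,g)\ge L,\qquad |\nabla^k\mathrm{Rm}|\le L^{-2-k}\quad(0\le k\le6).
\]
Every closed manifold, and more generally every manifold of bounded geometry, is $L$-regular for some $L>0$. The equation is preserved by the scaling
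\begin{equation}\label{eq:scaling}
 g\mapsto R^{-2}g,\qquad u(t,x)\mapsto R^{d/2}u(R^2t,x),
\end{equation}
which turns $(M,E,L)$ into $(M,R^2E,L/R)$.

By a \emph{solution} we mean a distributional solution $u\in L^\infty_{\rm loc}(I;H^1(N))$ such that
\begin{equation}\label{eq:class}
 \nabla u\in L^a_{\rm loc}(I\times N),\qquad |u|^{1+4/d}\in L^{a'}_{\rm loc}(I\times N)
\end{equation}
for some $2\le a<\infty$. For $d\le4$, condition \eqref{eq:class} holds automatically with $a=2$. On $\R^d$ it holds for the usual $H^1$ solutions with $a=q$. Solutions are continuous in $L^2$, weakly continuous in $H^1$, and conserve mass. On a closed surface, Burq--G\'erard--Tzvetkov~\cite{BGT} proved local well-posedness in $H^1$. There the maximal solution on $(-T_-,T_+)$ conserves energy, and $\|\nabla u(t)\|_2\to\infty$ at each finite endpoint.

On $\R^d$, blow-up for negative energy is due to Glassey~\cite{G} for finite variance and to Ogawa--Tsutsumi~\cite{OT} for radial data. X.~Liu~\cite{Liu} recently removed both assumptions. Yang~\cite{Y} and B.~Liu--Yang~\cite{LY} did the same for supercritical powers with scaling index $0<s_c\le\frac12$. For a mass-critical quadratic system that has no variance identity, Nguyen--Dinh~\cite{ND} obtained radial blow-up from a Riccati inequality for a localized virial.

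Outside Euclidean space, energy criteria have been found where an explicit virial weight is available. Examples are star-shaped domains (Kavian~\cite{K}), the circle (Ogawa--Tsutsumi~\cite{OT2}), spheres with symmetric data (Ma--Zhao~\cite{MZ}), and hyperbolic space with radial or finite-variance data (Banica~\cite{B}, Banica--Duyckaerts~\cite{BD}). Particular blow-up solutions can also be built by perturbing Euclidean ones; see \cite{BGT2,BCD}. A closed manifold, however, has no nonconstant convex function. It also has no exterior region of small mass, which is what the argument of \cite{Liu} starts from. To our knowledge, no energy criterion for general data was known even for the cubic equation on the round two-sphere.

Our aim is to prove such a criterion for all metrics of bounded geometry.

\begin{theorem}[Finite-time blow-up]\label{thm:main}
For $d\ge2$ and $m>0$ there is $C_*=C_*(d,m)$ with the following property. Let $(N,g)$ be $L$-regular, and let $u$ be a solution of \eqref{eq:nls} on $I$ such that
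\[
 M(u)\le m,\qquad E(u(t))\le-e\ \text{ for a.e. }t\in I,\qquad e\ge C_*L^{-2}.
\]
Then $|I|\le C_*/e$.

In particular, on a closed surface, every $u_0\in H^1$ with $M(u_0)\le m$ and $E(u_0)\le-C_*L^{-2}$ gives a solution of the cubic equation that blows up in finite time in both directions.
\end{theorem}

The underlying inequality holds at all energies. It shows that the mass cannot keep moving around the manifold as the blow-up time is approached. Let $Q$ be the Euclidean ground state, which solves $\Delta Q-Q+Q^{1+4/d}=0$.

\begin{theorem}[Concentration at a fixed point]\label{thm:conc}
Let $N$ be closed, and let $u$ be a solution on $(0,T)$, $T<\infty$, with energy bounded above. There is a measure $\mu$ on $N$ such that, for $t$ close to $T$,
\begin{equation}\label{eq:holder}
 \Big|\int f|u(t)|^2-\int f\,d\mu\Big|\le C\|f\|_{C^2}\sqrt{T-t}\qquad(f\in C^2(N)).
\end{equation}
If $\limsup_{t\uparrow T}\|\nabla u(t)\|_2=\infty$, then $\mu(\{x_0\})\ge\|Q\|_2^2$ for some $x_0\in N$.
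\end{theorem}

On $\R^d$ the limit measure was described in more detail by Zhang~\cite{Z}. His proof uses scale-invariant Strichartz estimates, which fail on spheres.

One might expect a stronger focusing nonlinearity to make Theorem~\ref{thm:main} easier. In fact the statement becomes false for the two-dimensional quintic equation, although negative energy does force blow-up for that equation on $\R^2$ by \cite{LY}.

\begin{theorem}[Failure for a supercritical power]\label{thm:counter}
On the round sphere $\mathbb S^2$, the equation $i\partial_tu+\Delta u+|u|^4u=0$ has smooth standing waves $e^{i\omega_nt}\varphi_n$ with
\[
 \sup_n\int|\varphi_n|^2<\infty,\qquad \frac12\int|\nabla\varphi_n|^2-\frac16\int|\varphi_n|^6\longrightarrow-\infty .
\]
\end{theorem}

We now describe the proof of Theorem~\ref{thm:main}. For a vector field $X$, let
\[
 \cM(X)=2\im\int_N\overline u\,X\cdot\nabla u,
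\]
and let $DX$ be the symmetric part of $\nabla X$. If $DX=g$, then $\frac d{dt}\cM(X)=8E$. Such a field is generally not available, and an error $g-DX$ is multiplied by the kinetic and potential energy densities. A bubble of width $\lambda$ carries kinetic energy of order $\lambda^{-2}$. We therefore need
\[
 g-DX\approx\ell(t,x)^2g,
\]
where $\ell(t,x)$ is the radius at which a ball around $x$ first holds a fixed small mass. This must hold at all bubbles simultaneously, while they move, split and merge.

Curvature obstructs this for gradient fields. If $\nabla^2\phi\le g$ near $x_0$ with equality at $x_0$, then $\nabla^3\phi(x_0)=0$, and the Ricci identity gives $\mathrm{Rm}(\cdot,\cdot)\nabla\phi=0$ at $x_0$. On a surface of nonzero curvature, $x_0$ must then be a critical point of $\phi$. In particular, no weight is exact on an open region in which a bubble is free to move.

Our field has three parts.
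\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item At each dyadic scale we take a truncated squared distance to finitely many centers, chosen by minimization. Minimality keeps the bubbles away from the walls between the cells. It also gives a favorable sign to the term created by changing the centers.
\item On the walls the error has a good sign but is very anisotropic. A first corrector removes it.
\item A second corrector, which is not a gradient, cancels the curvature error to second order at every bubble. The key estimate is that its time derivative is bounded independently of the number of scales involved.
\end{enumerate}
In suitable units, $y=-\cM(X)$ then satisfies $y'\ge-\frac{32}3E-C+cy^2$.

The last step, in which the defect controls the virial itself, is the mechanism of Nguyen--Dinh~\cite{ND}. Absorbing the nonlinear error into a degenerate kinetic term goes back to \cite{OT}. Mass-dependent multipliers with a favorable time derivative, and logarithmic averaging, appear in \cite{Y,LY} for one-dimensional marginals. Our cell structure is reminiscent of Graf's vector field~\cite{Gr}, and we smooth it with the regularized extremum of \cite[Lemma~I.5.18]{D}. The second corrector combines the classical recovery of a displacement from its strain with a Whitney-type gluing.

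\begin{remark}[The threshold]
On a closed manifold, the spatially constant solution of mass $m$ is global and has energy $-q^{-1}m^{q/2}\operatorname{vol}(N)^{-2/d}$. So the threshold must depend on the mass, and \eqref{eq:scaling} forces the factor $L^{-2}$. The hypothesis of Theorem~\ref{thm:main} holds on a nonempty open set of data whenever $m>\|Q\|_2^2$, as one sees by concentrating a compactly supported Euclidean function of negative energy. On $\R^d$ the number $L$ is arbitrary, and we recover the theorem of \cite{Liu}. We do not determine the optimal dependence of $C_*$ on $m$.
\end{remark}

\begin{remark}[The quadratic system]
Consider the system $i\partial_tu+\Delta u=-2v\overline u$, $i\partial_tv+\kappa\Delta v=-u^2$ of \cite{ND} on a four-manifold. For $\kappa=\frac12$, the quantities $\rho=|u|^2+2|v|^2$ and $j=2\im(\overline u\nabla u+\overline v\nabla v)$ satisfy \eqref{eq:continuity} and \eqref{eq:virial} below. The corresponding form $\cV$ has a positive kinetic part, a potential part bounded by $C\int|S|\rho^{3/2}$, and $\cV(g)=8E$. The proof of Theorem~\ref{thm:main} then applies without change. For $\kappa\ne\frac12$ the mass current differs from the momentum density, and our argument does not apply.
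\end{remark}

\section{A weighted estimate}\label{sec:weighted}

In Sections \ref{sec:weighted}--\ref{sec:virial}, $u$ is a solution with $M(u)\le m$, where we may assume $m\ge1$. The manifold is $L$-regular with $L$ large. Constants $C,c>0$ depend only on $d$ and $m$ unless a subscript says otherwise. A dot denotes a time derivative, and statements about time derivatives hold for a.e.\ $t$.

In normal coordinates at any point $y$, the metric satisfies $\|g_{ab}-\delta_{ab}\|_{C^6(B(0,10))}\le C_dL^{-2}$; see \cite{E}. Hence, on $B(y,2r)$ with $r\le1$, and for $0\le k\le2$,
\begin{equation}\label{eq:normal}
 \big|\nabla^k\big(\nabla^2\tfrac12\dist(\cdot,y)^2-g\big)\big|\le CL^{-2}r^{2-k},\qquad
 |\nabla^k\nabla^2x^a|\le CL^{-2}r^{1-k}.
\end{equation}

Put $\rho=|u|^2$ and $j=2\im(\overline u\nabla u)$, so that $\cM(X)=\int X\cdot j$. We write $\rho(A)=\int_A\rho$, and we identify vector fields with one-forms. For a real symmetric two-tensor $S$, set
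\[
 \cV(S)=4\int S(\nabla u,\nabla\overline u)-\frac4{d+2}\int\tr S\,|u|^q+\int\nabla\tr S\cdot\nabla\rho .
\]
Then $\cV(g)=8E$. The local conservation laws read
\begin{align}
 \frac d{dt}\int f\rho&=\cM(\nabla f),\label{eq:continuity}\\
 \frac d{dt}\cM(X)&=\cM(\dot X)+\cV(DX).\label{eq:virial}
\end{align}
Here $f\in C_c^1(N)$, and $X$ is locally Lipschitz in time with values in compactly supported $C^2$ fields. For smooth solutions these identities follow by integration by parts. For our solutions one mollifies in charts. The commutator with $\Delta_g$ tends to zero in $L^2_{\rm loc}$ by Friedrichs' lemma, and the nonlinear term converges by \eqref{eq:class}.

We measure the current by
\[
 \cJ(t)=\sup\{|\cM(X)|:\|X\|_{\Lip}\le1\},\qquad \|X\|_{\Lip}=\|X\|_\infty+\|\nabla X\|_\infty .
\]
On a ball $B$ of radius $r\le2$ we have the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
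 \int_B|u|^q\le C_d\,\rho(B)^{2/d}\int_B\big(|\nabla u|^2+r^{-2}\rho\big).
\end{equation}

\begin{lemma}[Weighted interpolation]\label{lem:GN}
There is $K_d$ with the following property. If $w:N\to(0,1]$ is $1$-Lipschitz and $\rho(B(x,w(x)))\le\mu$ for all $x$, then
\[
 \int w^2|u|^q\le K_d\,\mu^{2/d}\int\big(w^2|\nabla u|^2+\rho\big).
\]
\end{lemma}

\begin{proof}
Take a maximal disjoint family of balls $B(x_i,w(x_i)/100)$. The balls $B(x_i,w(x_i)/10)$ cover $N$ with overlap bounded in terms of $d$, and $w$ is comparable to $w(x_i)$ on each of them. Multiply \eqref{eq:GN} on these balls by $w(x_i)^2$ and sum.
\end{proof}

Fix $\eps=\eps(d)\in(0,1)$ with $K_d(8\eps)^{2/d}\le\frac12$, and define
\[
 \ell(t,x)=\sup\{r\in(0,1]:\rho(B(x,r))\le\eps/2\}.
\]
This function is positive and $1$-Lipschitz in $x$. Lemma~\ref{lem:GN} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:small-tensor}
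 |S|\le\ell^2,\quad|\nabla S|\le\ell\qquad\Longrightarrow\qquad|\cV(S)|\le C\Big(1+\int\ell^2|\nabla u|^2\Big).
\end{equation}

\section{Geometry of the cluster multipliers}\label{sec:geometry}

Let $r\in\{1,\frac12,\frac14,\dots\}$, and let $\delta=\delta(d,m)>0$ be small. For a finite set $\alpha\subset N$ put
\[
 f_y(x)=\tfrac12\big(\dist(x,y)^2-r^2\big),\qquad \psi_\alpha=\min\big(0,\min_{y\in\alpha}f_y\big).
\]
The function $\min(0,f_y(x))$ is $r$-Lipschitz in both $x$ and $y$. Let $\xi_y$ be independent random variables with a fixed smooth even density supported in $(-1,1)$, and define
\[
 \phi_\alpha=\mathbb E\min\big(0,\min_{y\in\alpha}(f_y+\delta r^2\xi_y)\big).
\]
Thus $\phi_\alpha=\Phi((f_y)_{y\in\alpha})$ for a smooth concave function $\Phi$, and $|\phi_\alpha-\psi_\alpha|\le\delta r^2$. The functions
\[
 \pi_y=(\partial_y\Phi)((f_{y'})_{y'\in\alpha}),\qquad \pi_0=1-\sum_{y\in\alpha}\pi_y
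\]
are smooth and nonnegative, and $\pi_y$ is supported in $B(y,\frac32r)$. The chain rule gives
\begin{equation}\label{eq:hessian}
 \nabla^2\phi_\alpha=(1-\pi_0)g-W_\alpha+S_\alpha,
\end{equation}
where
\[
 W_\alpha=-\sum_{y,y'}\partial_y\partial_{y'}\Phi\;df_y\otimes df_{y'}\ge0,\qquad S_\alpha=\sum_y\pi_y(\nabla^2f_y-g).
\]
The \emph{wall} $\Sigma_\alpha$ is the set where the two smallest of the numbers $0$ and $f_y$, $y\in\alpha$, differ by at most $2\delta r^2$. It lies within distance $\frac32r$ of $\alpha$. Off the wall, $W_\alpha=0$ and one of the functions $\pi_0,\pi_y$ is locally equal to $1$.

Fix a maximal $\delta r$-separated subset of $N$. A \emph{configuration} is a finite subset $\alpha$ of it, possibly empty. Its cost is
\[
 F_\alpha(t)=r^{-2}\int\phi_\alpha\rho+\eps|\alpha|.
\]
We call $\alpha$ \emph{active} at time $t$ if $F_\alpha(t)\le\inf_\beta F_\beta(t)+\delta$. Comparison with the empty configuration shows that $|\alpha|\le2m/\eps$ for active $\alpha$.

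\begin{lemma}[Geometry of active configurations]\label{lem:active}
One can choose $h,\delta\in(0,\frac1{100})$, depending only on $d$ and $m$, so that every active $\alpha$ satisfies:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho(B(y,r))\ge\eps$ for $y\in\alpha$;
\item $\rho(B(x,hr))\le\eps/2$ for $x\in\Sigma_\alpha$;
\item $\rho(B(x,hr))\le8\eps$ whenever $\pi_0(x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
 a_0=\frac\eps{2m},\qquad a=\frac{a_0\eps}{64m},\qquad h=\frac{aa_0}{64},\qquad \delta=\frac{h\eps}{3m+1}.
\]
For any finite $\beta\subset N$ let $F^0_\beta=r^{-2}\int\psi_\beta\rho+\eps|\beta|$. Moving the points of $\beta$ to the net changes $\psi_\beta$ by at most $\delta r^2$. Hence an active $\alpha$ satisfies
\begin{equation}\label{eq:almost-min}
 F^0_\alpha\le F^0_\beta+h\eps\qquad\text{for every finite }\beta\subset N.
\end{equation}

Removing $y$ from $\alpha$ raises $\psi_\alpha$ by at most $r^2/2$, and only on $B(y,r)$. Thus $\frac12\rho(B(y,r))\ge\eps-h\eps$, which gives (i). If $y'$ is another point of $\alpha$, the increase is also at most $r\dist(y,y')$. So distinct points of $\alpha$ are at distance at least $a_0r$.

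If $\pi_0(x)>0$, then $\psi_\alpha(x)\ge-\delta r^2$. Adding $x$ to $\alpha$ lowers $\psi_\alpha$ by at least $r^2/4$ on $B(x,hr)$ and raises it nowhere. Thus $\frac14\rho(B(x,hr))\le\eps+h\eps$, which gives (iii).

Now let $x\in\Sigma_\alpha$. By the separation just proved, there is $y\in\alpha$ with
\[
 a_0r/2\le\dist(x,y)\le2r,\qquad |f_y(x)-\psi_{\alpha\setminus\{y\}}(x)|\le2\delta r^2 .
\]
Move $y$ a distance $ar$ along the geodesic through $x$, towards $x$ to get $y_-$ and away from $x$ to get $y_+$. Let $\alpha_\pm$ be the resulting sets, and put $\Psi=\frac12(\psi_{\alpha_+}+\psi_{\alpha_-})-\psi_\alpha$. On $B(y,4r)$ we have $\frac12(f_{y_+}+f_{y_-})\le f_y+a^2r^2$, and $\Psi=0$ outside this ball. Concavity of the minimum gives $\Psi\le a^2r^2$ everywhere.

At the point $x$, use $\psi_{\alpha_+}\le\psi_{\alpha\setminus\{y\}}$ and $\psi_{\alpha_-}\le f_{y_-}\le f_y-aa_0r^2/4$. This yields $\Psi(x)\le(2\delta-8h)r^2$, and hence $\Psi\le-4hr^2$ on $B(x,hr)$. Averaging \eqref{eq:almost-min} over $\beta=\alpha_\pm$ gives
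\[
 4h\,\rho(B(x,hr))\le a^2m+h\eps=2h\eps ,
\]
which is (ii).
\end{proof}

From now on $h$ and $\delta$ are fixed. For active $\alpha$ we have $|\nabla^k\pi_y|\le Cr^{-k}$ for $k\le3$, and $|\nabla^kW_\alpha|\le Cr^{-k}$ for $k\le2$. By (i), $\ell\le3r$ within distance $2r$ of $\alpha$. Together with (ii), this shows that the $hr/2$-neighborhood of $\Sigma_\alpha$ is contained in
\begin{equation}\label{eq:Ar}
 A_r(t)=\{x:\ hr/2\le\ell(t,x)\le3r\}.
\end{equation}
Each point belongs to at most $C$ of the sets $A_r$.

The set of $y$ with $\rho(B(y,r))\ge\eps$ is covered by at most $m/\eps$ balls of radius $2r$. So at most $C$ configurations are active at a given time and scale. Since $u$ is continuous in $L^2$, on a compact time interval only finitely many configurations are ever active at each scale, and at all small scales only the empty one is. The same is therefore true of the nonzero fields constructed below.

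At each scale define probabilities
\[
 p_\alpha(t)=\delta^{-1}\big(\nu(t)-F_\alpha(t)\big)_+,
\]
where $\nu(t)$ is determined by $\sum_\alpha p_\alpha=1$. Then $\nu\le\inf F+\delta$, so $p_\alpha>0$ only for active $\alpha$. The functions $\nu$ and $p_\alpha$ are locally Lipschitz. Almost everywhere, $\dot p_\alpha=0$ where $p_\alpha=0$, while $\dot F_\alpha=\dot\nu-\delta\dot p_\alpha$ where $p_\alpha>0$. Since $\sum\dot p_\alpha=0$ and $\cM(\nabla\phi_\alpha)=r^2\dot F_\alpha$, we obtain
\begin{equation}\label{eq:switch}
 \sum_\alpha\dot p_\alpha\,\cM(\nabla\phi_\alpha)=-\delta r^2\sum_\alpha\dot p_\alpha^2 .
\end{equation}

In a sum $\sum_{r,\alpha}$, the index $\alpha$ runs over the active configurations at scale $r$. Writing $\pi_{0,\alpha}$ for the function $\pi_0$ of $\alpha$, we define the defect weight and the kinetic defect by
\[
 b=\sum_{r,\alpha}r^2p_\alpha\pi_{0,\alpha},\qquad \cD(t)=\int b\,|\nabla u|^2 .
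\]

\begin{lemma}[Coercivity of the defect]\label{lem:defect}
We have $\ell^2\le36\,b$, $|\nabla\sqrt b|\le C$, and $\cV(bg)\ge\cD-C$.
\end{lemma}

\begin{proof}
If $3r<\ell(x)$, then $\pi_{0,\alpha}(x)=1$ for all active $\alpha$ at scale $r$. The largest such $r$ is at least $\ell(x)/6$, so $b\ge\ell^2/36$. The gradient of $\pi_{0,\alpha}$ is supported in $A_r$. Hence $|\nabla b|\le C\ell\le C\sqrt b$.

Let $r$ be the largest scale that contributes to $b(x)$. Then $b(x)\le\frac43r^2$, and $\rho(B(x,hr))\le8\eps$ by Lemma~\ref{lem:active}(iii). So Lemma~\ref{lem:GN} applies with $w=c\sqrt b$ and $\mu=8\eps$. It gives $\int b|u|^q\le\frac12\cD+C$. Therefore
\[
 \cV(bg)\ge4\cD-2\cD-C-C\sqrt\cD\ge\cD-C.\qedhere
\]
\end{proof}

\section{Correctors for the walls and the curvature}\label{sec:correctors}

We now remove the terms $W_\alpha$ and $S_\alpha$ from \eqref{eq:hessian}. Both correctors depend on the solution and have the regularity required in \eqref{eq:virial}.

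\begin{proposition}[Wall corrector]\label{prop:wall}
Let $W\ge0$ be a smooth time-independent symmetric tensor supported in $B(z,s)$, where $s\le1$. Assume that $|\nabla^kW|\le s^{-k}$ for $k\le2$. For every $\eta\in(0,1)$ there is a field $Z(t)$ supported in $B(z,s)$ such that $|Z|\le\eta s$, $|\nabla Z|\le C$, and
\[
 \frac d{dt}\cM(Z)-\cV(W)\le\eta\int_{B(z,2s)}|\nabla u|^2+C_\eta s^{-2}\rho(B(z,2s)).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:scaling} we may take $s=1$. We use normal coordinates at $z$, keep the Riemannian measure in all integrals, and write $B=B(z,2)$. Choose a smooth, even, nonnegative, positive definite function $G$ supported in the unit ball, with $G(0)=1$. Put $G_r=G(\cdot/r)$. For $\mu\in(0,1)$ and small dyadic $r$, define
\[
 m_r(x)=\mu+\int G_r(x-y)\rho(y),\qquad
 (Z_r)_a(x)=\frac{W_{ab}(x)}{m_r(x)}\int(x-y)^bG_r(x-y)\rho(y).
\]
Let $Z$ be the average of $Z_r$ over $r=2^{-n-1},\dots,2^{-2n}$. We will choose $\mu$ small and then $n$ large.

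All errors are controlled by the kernels
\[
 k_r(x,y)=\big(|x-y|/r\big)^{1/2}\mathbf 1_{|x-y|<r},\qquad\text{for which}\quad\sum_rk_r\le C .
\]
In particular, $\sigma_r(x)=\int k_r(x,y)\rho(y)$ satisfies $\sum_r\sigma_r\le C$.

\emph{Spatial derivatives.} We have $|Z_r|\le C_\mu r\sigma_r$ and $\nabla Z_r=(1-\mu/m_r)W+O(C_\mu\sigma_r)$. Hence
\[
 \nabla Z-W=-\vartheta W+O(C_\mu/n),\qquad\vartheta=\frac1n\sum_r\frac\mu{m_r}\in(0,1],
\]
and $|\nabla^2Z|\le C_{\mu,n}$. The kinetic part of $\cV(-\vartheta W)$ is nonpositive. Using \eqref{eq:GN} on $B$, we get
\[
 \cV(DZ-W)\le C\int_{B(z,1)}\vartheta|u|^q+\frac{C_\mu}n\int_B(|\nabla u|^2+\rho)+C_{\mu,n}\int_B|u||\nabla u| .
\]
Cover $B(z,1)$ with bounded overlap by balls $B'$ of radius $c4^{-n}$. Here $c$ is so small that $m_r\ge\mu+\frac12\rho(B')$ on $B'$ for all scales in the average. By \eqref{eq:GN},
\[
 \int_{B(z,1)}\vartheta|u|^q\le C\omega(\mu)\int_B|\nabla u|^2+C_n\rho(B),\qquad
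 \omega(\mu)=\sup_{0\le a\le m}\frac{2\mu\,a^{2/d}}{2\mu+a}.
\]
Note that $\omega(\mu)\to0$ as $\mu\to0$.

\emph{Time derivative.} By \eqref{eq:continuity}, $|\dot m_r|\le Cr^{-1}\|j\|_{L^1(B)}$ on $B(z,1)$. Differentiating the numerator of $Z_r$ in the same way gives
\[
 \cM(\dot Z_r)=-\iint G_r(x-y)\frac{W_{ab}(x)}{m_r(x)}j^a(x)j^b(y)+O(C_\mu e_r),
\]
where
\[
 e_r=\int_B\int_Bk_r(x,y)|j(x)||j(y)|+\|j\|_{L^1(B)}\int_B\sigma_r|j| .
\]
Let $A$ be the nonnegative square root of the matrix $(W_{ab}/m_r)$. The matrix square root is $\frac12$-H\"older, so $|A(x)-A(y)|\le C_\mu(|x-y|/r)^{1/2}$. Up to another error $O(C_\mu e_r)$, the main term thus equals
\[
 -\iint G_r(x-y)\,\big(A(x)j(x)\big)\cdot\big(A(y)j(y)\big).
\]
This is nonpositive because $G$ is positive definite. Averaging in $r$, we find
\[
 \cM(\dot Z)\le\frac{C_\mu}n\|j\|_{L^1(B)}^2\le\frac{C_\mu}n\int_B|\nabla u|^2 .
\]
Insert these bounds in \eqref{eq:virial}, choose $\mu$ and then $n$, and apply Young's inequality to $|u||\nabla u|$.
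\end{proof}

The curvature error has no sign, and it is present on the bubbles themselves. It has to be cancelled to second order.

\begin{proposition}[Curvature corrector]\label{prop:curv}
Let $S$ be a smooth time-independent symmetric tensor supported in $B(z,s)$, where $s\le2$. Assume that $|\nabla^kS|\le s^{2-k}$ for $k\le2$. There is a field $Y(t)$ supported in $B(z,2s)$ such that
\begin{equation}\label{eq:Y}
\begin{aligned}
 \|Y\|_{\Lip}&\le Cs^2,&\qquad\|\dot Y\|_{\Lip}&\le C\cJ,\\
 |DY-S|&\le C\ell^2,&\qquad|\nabla(DY-S)|&\le C\ell .
\end{aligned}
\end{equation}
Consequently,
\begin{equation}\label{eq:Y-virial}
 \Big|\frac d{dt}\cM(Y)-\cV(S)\Big|\le C(1+\cD+\cJ^2).
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{eq:Y-virial} follows from \eqref{eq:Y}, \eqref{eq:virial}, \eqref{eq:small-tensor} and Lemma~\ref{lem:defect}. To construct $Y$ we use normal coordinates at $z$, in which
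\[
 (DP)_{ab}=\tfrac12(\partial_aP_b+\partial_bP_a)-\Gamma_{ab}^fP_f .
\]
For a polynomial one-form $P$ of degree at most two, $\|P\|$ denotes the largest absolute value of its coefficients.

\emph{Step 1: correction at one point.} Given a symmetric tensor $\cE$ and a point $c$, put
\[
 A_{ab}=\cE_{ab}(c),\qquad H_{eab}=\partial_e\cE_{ab}(c)+\Gamma^f_{ab}(c)A_{ef},\qquad B_{eab}=H_{eab}+H_{aeb}-H_{bea},
\]
and
\begin{equation}\label{eq:R}
 R[\cE,c]_b(y)=A_{ab}(y-c)^a+\tfrac12B_{eab}(y-c)^e(y-c)^a .
\end{equation}
We have $B_{eab}=B_{aeb}$ and $B_{eab}+B_{eba}=2H_{eab}$. Hence $\cE-DR[\cE,c]$ and its first derivatives vanish at $c$.

\emph{Step 2: local centers of mass.} Fix an integer $n\ge100dm/\eps$, and put $s_k=(4n)^{-k}s$. For $k\ge1$ and $1\le i\le n$, the \emph{grid} $(k,i)$ is the union of the hyperplanes $\{x^a\in s_k(\mathbb Z+i/n)\}$, $1\le a\le d$. Choose cutoffs $0\le\beta_{k,i}\le1$, smooth at scale $s_k$, such that:
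\begin{itemize}[leftmargin=*]
\item $\beta_{k,i}=1$ at points of $B(0,3s)$ within distance $s_{k+1}$ of the grid;
\item $\beta_{k,i}$ is supported in $B(0,4s)$, at distance less than $2s_{k+1}$ from the grid.
\end{itemize}
Then $\sum_i\beta_{k,i}\le d$, so $\int\beta_{k,i}\rho\le\eps/32$ for some $i$. Let $w_{k,i}(t)$ be proportional to $(\eps/16-\int\beta_{k,i}\rho)_+$, normalized by $\sum_iw_{k,i}=1$. By \eqref{eq:continuity},
\begin{equation}\label{eq:wdot}
 |\dot w_{k,i}|\le C\cJ s_k^{-2}.
\end{equation}

Consider the decreasing sequence of open sets
\[
 \Omega_k=\big\{(t,x):\ |x|<2s,\ \ \rho(\{|y-x|<s_{k+1}\})>\eps/8\big\}.
\]
Let $(t,x)\in\Omega_k$. If $x$ lies on the grid $(k,i)$, then $w_{k,i}$ vanishes near $t$, and we omit this index $i$. Otherwise $x$ is interior to a cube $K$ of the grid. Fix for each cube a nonnegative cutoff $\chi_K$, smooth at scale $s_k$, equal to $1$ on $2K$ and supported in $3K$. Set
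\[
 c_{k,i}=\frac{\int y\,\chi_K\rho}{\int\chi_K\rho}.
\]
The denominator exceeds $\eps/8$. The point $c_{k,i}$ is locally independent of $x$, and
\begin{equation}\label{eq:c}
 |\dot c_{k,i}|\le C\cJ/s_k,\qquad |c_{k,i}-x|\le C\int_{|y-x|\le2\sqrt d\,s_k}|y-x|\,\rho(y).
\end{equation}
At level $k=0$ we use a single fixed point $c_0$ with $|c_0|=s$ and weight one. Both $S$ and $\partial S$ vanish there.

Put $\tau_k=\max_i|c_{k,i}-x|+\max_i|c_{k-1,i}-x|$. Summing a geometric series under the integral in \eqref{eq:c} gives
\begin{equation}\label{eq:tau}
 \sum_{k:\,(t,x)\in\Omega_k}\frac{\tau_k}{s_k}\le C .
\end{equation}
In particular $\tau_k\le Cs_k$. It is \eqref{eq:tau} that prevents a loss proportional to the number of scales.

\emph{Step 3: iteration.} Let $P_0=0$ and $\cE_0=S$. For $(t,x)\in\Omega_k$ define
\[
 R_{k,i}=R[\cE_{k-1},c_{k,i}],\qquad P_{k,i}=P_{k-1}+R_{k,i},\qquad\cE_{k,i}=S-DP_{k,i},
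\]
\[
 P_k=\sum_iw_{k,i}P_{k,i},\qquad\cE_k=S-DP_k=\sum_iw_{k,i}\cE_{k,i}.
\]
The coefficients of these polynomials are locally independent of $x$ and locally Lipschitz in $t$. By Step 1,
\begin{equation}\label{eq:vanish}
 \cE_{k,i}(c_{k,i})=0,\qquad\partial\cE_{k,i}(c_{k,i})=0 .
\end{equation}
Also $|\partial^2\cE_{k,i}|\le Cn_k$, where $n_k=1+\max_i\|P_{k,i}\|$. Taylor's formula gives $\|R_{k,i}\|\le Cs_kn_{k-1}$. Thus $n_k\le(1+Cs_k)n_{k-1}$, and so $n_k\le C$. Applying Taylor's formula again,
\begin{equation}\label{eq:E-size}
 |\cE_{k-1}(c_{k,i})|\le C\tau_k^2,\qquad|\partial\cE_{k-1}(c_{k,i})|\le C\tau_k .
\end{equation}
Hence the increments $V_k=P_k-P_{k-1}=\sum_iw_{k,i}R_{k,i}$ satisfy
\begin{equation}\label{eq:V}
 |\partial^lV_k(x)|\le C\tau_k^{3-l}\qquad(0\le l\le2),
\end{equation}
and so does each $R_{k,i}$.

We turn to time derivatives. Put
\[
 a_k=\max_i\|\dot P_{k,i}\|,\qquad a_0=0,\qquad\nu_k=\cJ/s_k+s_ka_{k-1}.
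\]
Differentiate \eqref{eq:vanish} at level $k-1$ and use \eqref{eq:c}. At the point $c_{k-1,i}$ this gives $\dot\cE_{k-1,i}=0$ and $|\partial\dot\cE_{k-1,i}|\le C\cJ/s_k$. Moreover $|\partial^2\dot\cE_{k-1,i}|\le Ca_{k-1}$. Within distance $\tau_k$ of that point we therefore have
\[
 |\dot\cE_{k-1,i}|\le C\tau_k\nu_k,\qquad|\partial\dot\cE_{k-1,i}|\le C\nu_k .
\]
Now include the derivatives of the weights and of $c_{k,i}$, using \eqref{eq:wdot} and \eqref{eq:c}. The bounds \eqref{eq:E-size} hold for each summand of $\cE_{k-1}$. It follows that the coefficients $A,B$ of $R_{k,i}$ in \eqref{eq:R} obey $|\dot A|\le C\tau_k\nu_k$ and $|\dot B|\le C\nu_k$. Hence
\[
 \|\dot R_{k,i}\|+\|\dot V_k\|\le C\nu_k,\qquad|\partial^l\dot V_k(x)|\le C\tau_k^{2-l}\nu_k\quad(l=0,1).
\]
Since $P_{k,i}=V_1+\dots+V_{k-1}+R_{k,i}$, we get $a_k\le C\sum_{l\le k}\nu_l$. Multiplying by $s_k$ yields
\[
 s_ka_k\le C\cJ+C\sum_{l<k}s_l\,(s_la_l).
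\]
The discrete Gronwall inequality gives $s_ka_k\le C\cJ$. Thus $\nu_k\le C\cJ/s_k$, and
\begin{equation}\label{eq:Vdot}
 |\partial^l\dot V_k(x)|\le C\cJ\,\tau_k^{2-l}/s_k\qquad(l=0,1).
\end{equation}

\emph{Step 4: gluing.} Take a smooth $\chi$ with $\mathbf 1_{B(0,1/2)}\le\chi\le\mathbf 1_{B(0,1)}$. Take a smooth $\theta:\R\to[0,1]$ that vanishes on $(-\infty,\eps/4]$ and equals $1$ on $[\eps/2,\infty)$. For $|x|<2s$ set
\[
 \Theta_k(t,x)=\theta\Big(\int\chi\Big(\frac{x-y}{s_{k+1}}\Big)\rho(y)\Big),\qquad Y(t,x)=\sum_{k\ge1}\Theta_k(t,x)V_k(x).
\]
The support of $\Theta_k$ in $\{|x|<2s\}$ is contained in $\Omega_k$. The sum is finite on compact time intervals, so $Y$ is smooth in $x$. If $|x|\ge\frac32s$, all the centers lie outside $B(0,s)$ and all $P_k$ vanish. We may therefore extend $Y$ by zero.

We have $|\partial^l\Theta_k|\le Cs_k^{-l}$ and, by \eqref{eq:continuity}, $|\partial^l\dot\Theta_k|\le C\cJ s_k^{-2-l}$. Thus \eqref{eq:V} gives $\|Y\|_{\Lip}\le Cs^2$. By \eqref{eq:V}, \eqref{eq:Vdot} and \eqref{eq:tau},
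\[
 |\dot Y|+|\partial\dot Y|\le C\cJ\sum_k\tau_k/s_k\le C\cJ .
\]

Finally fix $(t,x)$ with $|x|<2s$. Let $k\ge1$ be the largest index with $s_{k+1}\ge8\ell(t,x)$, or let $k=0$ if there is none. Then $s_k\le C\ell$, and $\Theta_1=\dots=\Theta_k=1$ near $x$. So near $x$,
\[
 S-DY=\cE_k-D\sum_{l>k}\Theta_lV_l .
\]
By \eqref{eq:vanish} and \eqref{eq:V}, this is $O(s_k^2)$ at $x$, and its gradient there is $O(s_k)$. This proves \eqref{eq:Y}.
\end{proof}

\section{Virial-defect inequality}\label{sec:virial}

The defect $\cD$ does not control the momentum of a very small bubble, so we need one more quantity. For a configuration $\alpha$ at scale $r$, let $\zeta$ range over the functions $\pi_yx^a$. Here $y\in\alpha$, and $x^1,\dots,x^d$ are fixed normal coordinates at $y$. Put $I_\zeta=\int\zeta\rho$. Then $|I_\zeta|\le Cr$, $\dot I_\zeta=\cM(\nabla\zeta)$ and $|\dot I_\zeta|\le C\cJ/r$. Define
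\[
 \cA=\sum_{r,\alpha}r^4\dot p_\alpha^2,\qquad\cB=\sum_{r,\alpha,\zeta}r^2p_\alpha^2\dot I_\zeta^2 .
\]

\begin{lemma}[The defects control the current]\label{lem:current}
We have $\cJ^2\le C(\cD+\cB)$.
\end{lemma}

\begin{proof}
Fix $t$. We first prove the following claim. Let $x_0\in N$, let $r\le1$ be dyadic, and let $v\in T_{x_0}N$ with $|v|\le r$. Then there is a field $U$ supported in $B(x_0,4r)$ with
\begin{equation}\label{eq:U}
 U(x_0)=v,\qquad\|U\|_{\Lip}\le C,\qquad|\cM(U)|\le C\sqrt{\cD+\cB}.
\end{equation}
Choose $\alpha$ at scale $r$ with $p_\alpha\ge c$. If some $\pi_y$ equals $1$ near $x_0$, let $U$ be a combination of the fields $\nabla(\pi_yx^a)$ with coefficients $O(r)$. Then $|\cM(U)|\le C\sqrt\cB$. Otherwise $x_0\in\Sigma_\alpha$ or $\pi_0(x_0)=1$. In both cases $b(x_0)\ge cr^2$. By Lemma~\ref{lem:defect}, $b\ge cr^2$ on a ball $B(x_0,cr)$, with a smaller $c$. A bump field $U$ supported in this ball satisfies $|U|\le C\sqrt b$, so $|\cM(U)|\le C\sqrt\cD$. This proves the claim.

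Next we choose points $x_1,x_2,\dots$ in $\{\ell<1\}$. At each stage consider the points $x$ whose ball $B(x,\ell(x))$ is disjoint from the balls already chosen. Pick one at which $\ell$ is at most twice its infimum over these points. Each chosen ball has mass $\eps/2$, so the process stops after $n\le2m/\eps$ steps. If $\ell(x)<1$, the first chosen ball that meets $B(x,\ell(x))$ has radius at most $2\ell(x)$. Thus
\begin{equation}\label{eq:anchors}
 \min\big(1,\dist(x,\{x_1,\dots,x_n\})\big)\le3\ell(x)\qquad(x\in N).
\end{equation}

Let $\|X\|_{\Lip}\le1$. We make $X$ vanish at $x_1,\dots,x_n$ in turn. Suppose the current field $X'$ vanishes at $x_1,\dots,x_{i-1}$, and let $d_i=\min(1,\dist(x_i,\{x_1,\dots,x_{i-1}\}))$. Then $|X'(x_i)|\le d_i\|X'\|_{\Lip}$. Choose a dyadic $r\in(d_i/10,d_i/5]$. Subtract a field from \eqref{eq:U}, multiplied by at most $10\|X'\|_{\Lip}$, to cancel $X'(x_i)$. The earlier zeros are preserved, and the Lipschitz norm grows by a bounded factor.

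After $n$ steps, the remainder is bounded by $C\ell\le C\sqrt b$ because of \eqref{eq:anchors}. Its virial is at most $C\sqrt\cD$. Adding the contributions of the subtracted fields proves the lemma.
\end{proof}

\begin{proposition}[Coercive virial inequality]\label{prop:coercive}
There are $L_0,C,c>0$, depending only on $d$ and $m$, with the following property. If $N$ is $L$-regular with $L\ge L_0$ and $M(u)\le m$, then there is a locally Lipschitz function $y$ on $I$ such that
\begin{equation}\label{eq:coercive}
 |y|\le C\cJ,\qquad y'\ge-\tfrac{32}3E(u(t))-C+c\cJ^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$, to be fixed below. The constants denoted by $C$ do not depend on $\eta$ or $L$. Write
\[
 \cR=L^{-2}(1+\cD+\cA+\cB).
\]

\emph{Step 1: the field.} Let $\alpha$ be a configuration at scale $r$ that is active at some time. Split $W_\alpha$ into at most $C$ nonnegative pieces, supported in balls of radius $hr/4$ centered on $\Sigma_\alpha$. Proposition~\ref{prop:wall} gives a field $Z_\alpha$ with $\|Z_\alpha\|_{\Lip}\le C$. Whenever $\alpha$ is active, \eqref{eq:Ar} and Lemma~\ref{lem:defect} give
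\begin{equation}\label{eq:Z}
\begin{aligned}
 |\cM(Z_\alpha)|&\le C\eta\Big(\int_{A_r}b|\nabla u|^2\Big)^{1/2},\\
 r^2\Big(\frac d{dt}\cM(Z_\alpha)-\cV(W_\alpha)\Big)&\le C\eta\int_{A_r}b|\nabla u|^2+C_\eta\rho(A_r).
\end{aligned}
\end{equation}

For $\zeta=\pi_yx^a$ write $\nabla^2\zeta=S_\zeta+T_\zeta$, where $S_\zeta=\pi_y\nabla^2x^a$. The tensor $T_\zeta$ is supported in $\Sigma_\alpha$ and satisfies $|T_\zeta|+r|\nabla T_\zeta|\le C/r$.

By \eqref{eq:normal}, Proposition~\ref{prop:curv} applies with $s=2r$ to each summand of $cL^2S_\alpha$ and to $cL^2rS_\zeta$. Using Lemma~\ref{lem:current}, we obtain fields $Y_\alpha$ and $Y_\zeta$ with
\begin{gather}
 \|Y_\alpha\|_{\Lip}+r\|Y_\zeta\|_{\Lip}\le CL^{-2}r^2,\label{eq:Ysize}\\
 \Big|\frac d{dt}\cM(Y_\alpha)-\cV(S_\alpha)\Big|+r\Big|\frac d{dt}\cM(Y_\zeta)-\cV(S_\zeta)\Big|\le C\cR .\label{eq:Yerr}
\end{gather}
Set $X_\alpha=\nabla\phi_\alpha+Z_\alpha-Y_\alpha$ and $X_\zeta=\nabla\zeta-Y_\zeta$, and define
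\[
 X=\sum_{r,\alpha}r^2p_\alpha X_\alpha-\eta\sum_{r,\alpha,\zeta}r^2p_\alpha^2I_\zeta X_\zeta,\qquad y=-\cM(X).
\]
On compact time intervals only finitely many terms are nonzero. The fields $X_\alpha$ and $I_\zeta X_\zeta$ have Lipschitz norm at most $C$. Hence $\|X\|_{\Lip}\le C$ and $|y|\le C\cJ$.

\emph{Step 2: the derivative.} We have $-y'=\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
\begin{align*}
 \mathrm I&=\sum r^2p_\alpha\frac d{dt}\cM(X_\alpha),&
 \mathrm{II}&=\sum r^2\dot p_\alpha\cM(X_\alpha),\\
 \mathrm{III}&=-\eta\sum r^2p_\alpha^2\frac d{dt}\big(I_\zeta\cM(X_\zeta)\big),&
 \mathrm{IV}&=-2\eta\sum r^2p_\alpha\dot p_\alpha I_\zeta\cM(X_\zeta).
\end{align*}

Since $\sum_rr^2=\frac43$,
\[
 \sum r^2p_\alpha\cV\big((1-\pi_{0,\alpha})g\big)=\tfrac{32}3E-\cV(bg).
\]
Combine this with \eqref{eq:hessian}, \eqref{eq:Z}, \eqref{eq:Yerr} and Lemma~\ref{lem:defect}. The sets $A_r$ have bounded overlap, so
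\[
 \mathrm I\le\tfrac{32}3E-\cD+C\eta\cD+C_\eta+C\cR .
\]

For $\mathrm{II}$ we use \eqref{eq:switch}, the first bound in \eqref{eq:Z}, and \eqref{eq:Ysize}. At each scale at most $C$ of the $\dot p_\alpha$ are nonzero, and they belong to active configurations. The Cauchy--Schwarz inequality gives
\[
 \mathrm{II}\le-\delta\cA+C\eta\sqrt{\cA\cD}+C\cR .
\]

By \eqref{eq:Ysize}, $\cM(X_\zeta)=\dot I_\zeta+O(L^{-2}r\cJ)$. Together with \eqref{eq:Yerr} and Lemma~\ref{lem:current}, this gives
\[
 \frac d{dt}\big(I_\zeta\cM(X_\zeta)\big)=\dot I_\zeta^2+I_\zeta\cV(T_\zeta)+O(\cR).
\]
By \eqref{eq:Ar}, the tensor $T=\sum r^2p_\alpha^2I_\zeta T_\zeta$ satisfies $|T|\le C\ell^2$ and $|\nabla T|\le C\ell$. So \eqref{eq:small-tensor} yields
\[
 \mathrm{III}\le-\eta\cB+C\eta(1+\cD)+C\cR .
\]

Finally, $r^2p_\alpha|\dot p_\alpha I_\zeta\dot I_\zeta|\le C(r^2|\dot p_\alpha|)(rp_\alpha|\dot I_\zeta|)$, and therefore
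\[
 \mathrm{IV}\le C\eta\sqrt{\cA\cB}+C\cR .
\]

\emph{Step 3: absorption.} We have $C\eta\sqrt{\cA\cB}\le\frac\eta2\cB+C^2\eta\cA$. Fixing $\eta=\eta(d,m)$ small enough, we obtain
\[
 -y'\le\tfrac{32}3E+C-\tfrac12(\cD+\delta\cA+\eta\cB)+C\cR .
\]
Now choose $L_0$ so large that $C\cR\le1+\frac14(\cD+\delta\cA+\eta\cB)$. Lemma~\ref{lem:current} then gives \eqref{eq:coercive}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C$ be the constant in \eqref{eq:coercive}, and put $e_0=C+1$. Rescale by \eqref{eq:scaling} with $R^2=e_0/e$. The new solution has energy at most $-e_0$. If $e\ge e_0L_0^2L^{-2}$, the new manifold is $L_0$-regular. Proposition~\ref{prop:coercive} then gives
\[
 y'\ge1+c\cJ^2\ge1+c_1^2y^2
\]
for some $c_1=c_1(d,m)>0$. Hence
\[
 \frac d{dt}\arctan(c_1y)\ge c_1 .
\]
The rescaled interval therefore has length at most $\pi/c_1$. In the original variables, $|I|\le\pi e_0/(c_1e)$. We may take $C_*=e_0\max(L_0^2,\pi/c_1)$.
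\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
For small $\tau>0$, rescale with $R=\sqrt\tau$ and translate time so that $(T-4\tau,T)$ becomes $(0,4)$. The rescaled manifold is $L_0$-regular, and the rescaled energy is at most $1$. By \eqref{eq:coercive},
\[
 y'\ge-C+c\cJ^2\ge-C+cy^2\qquad\text{on }(0,4).
\]
This forces $|y|\le C$ on $[1,3]$. Indeed, a larger positive value would blow up forward within unit time, and a large negative value would blow up backward. Integrating over $[2,3]$ gives $\int_2^3\cJ^2\,dt\le C$.

In the rescaled metric, $\|\nabla f\|_{\Lip}\le C\sqrt\tau\,\|f\|_{C^2(N,g)}$. By \eqref{eq:continuity}, the variation of $\int f|u|^2$ over $[T-2\tau,T-\tau]$ is at most $C\sqrt\tau\|f\|_{C^2}$. Summing over $\tau=2^{-k}(T-t)$ shows that $\int f|u(t)|^2$ converges at the rate \eqref{eq:holder}. By conservation of mass, the limit is given by a measure $\mu$.

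Suppose that every atom of $\mu$ has mass less than $\|Q\|_2^2$. If there are atoms, there is a largest one. So for some $\gamma\in(0,\frac14)$ all of them satisfy $(\mu(\{x\})/\|Q\|_2^2)^{2/d}\le1-3\gamma$. Let $\sigma>0$, and let $x_1,\dots,x_n$ be the atoms of mass at least $\sigma$. Choose cutoffs $0\le\chi_i\le1$, equal to $1$ near $x_i$, with disjoint and sufficiently small supports. Weinstein's sharp inequality~\cite{W} on $\R^d$ states that
\[
 \frac1q\int|v|^q\le\frac12\Big(\frac{\|v\|_2^2}{\|Q\|_2^2}\Big)^{2/d}\int|\nabla v|^2 .
\]
Applied in normal coordinates, it gives for $t$ near $T$
\[
 \frac1q\sum_i\int|\chi_iu|^q\le\frac{1-2\gamma}2\|\nabla u\|_2^2+O(1).
\]
The closure of the set where no $\chi_i$ equals $1$ can be covered by balls of one small radius, with overlap at most $C_d$, whose closures have $\mu$-measure less than $2\sigma$. By \eqref{eq:GN}, this set contributes at most $C_d\sigma^{2/d}\|\nabla u\|_2^2+O(1)$ to $\int|u|^q$. For $\sigma$ small in terms of $\gamma$ and $d$, we conclude that $E(u(t))\ge\frac\gamma2\|\nabla u(t)\|_2^2-O(1)$. So the gradient stays bounded as $t\uparrow T$.
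\end{proof}

\section{A supercritical counterexample}\label{sec:counter}

The standing waves consist of two thin parallel rings, one on each side of the equator. Their mutual attraction balances their tendency to contract towards the poles. Clusters held by a similar balance are known for Schr\"odinger equations with a potential; see Kang--Wei~\cite{KW}. Here a shooting argument suffices, and it also gives the sign of the energy.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\theta$ be the latitude, let $\lambda>0$ be small, and put $\Lambda=\log(1/\lambda)$ and $x_*=\pi/(2\lambda)$. In this proof all constants are absolute. We look for $u=e^{it/\lambda^2}\varphi$ with $\varphi=\lambda^{-1/2}U(|\theta|/\lambda)$. This leads to
\begin{equation}\label{eq:ode}
 \big(\cos(\lambda x)U'\big)'=\cos(\lambda x)(U-U^5),\qquad U(0)=a,\quad U'(0)=0,
\end{equation}
where we take $a\in[\lambda^2,\lambda^{1/2}]$. The function $H=U'^2-U^2+\frac13U^6$ satisfies
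\[
 H'=2\lambda\tan(\lambda x)U'^2\ge0,\qquad U'^2\le H+1 .
\]
So $U$ exists on $[0,x_*)$, and
\begin{equation}\label{eq:H}
 0\le H(x)+a^2-\tfrac13a^6\le C\lambda^{3/2}\qquad(0\le x\le\lambda^{-1/4}).
\end{equation}

Let $x_1$ be the first point where $U=\frac12$. Before $x_1$ we have $U'\ge0$ and $U''\ge\frac{15}{16}U$, so $x_1\le C\Lambda$. On that interval also $U''\le U+U'$, so $x_1\ge c\Lambda$.

By \eqref{eq:H}, as $\lambda\to0$ the function $U(x_1+\cdot)$ converges in $C^2_{\rm loc}$, uniformly in $a$, to a positive homoclinic solution of $U''=U-U^5$. Hence $U$ passes through one maximum and returns to $\frac12$, with negative slope, at a point $x_2\le x_1+C$. This point depends continuously on $a$. Since $\tan(\lambda x)\ge c\lambda\Lambda$ on $[x_1,x_2]$,
\begin{equation}\label{eq:gain}
 H(x_2)-H(x_1)\ge c\lambda^2\Lambda .
\end{equation}

Follow $(U,U')$ from $x_2$ in the quadrant $\{U>0,\ U'<0\}$. By uniqueness it cannot reach the origin. It can leave only transversally, either through $U=0$, or through $U'=0$, where $U''>0$. The two corresponding sets of parameters $a$ are relatively open and disjoint. We check that both are nonempty.

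If $a=\lambda^2$, then $H\ge\lambda^2$ after $x_2$ by \eqref{eq:gain}. So $U'^2\ge\lambda^2+U^2/2$ in the quadrant, and $U$ reaches zero before $x_2+C\Lambda$.

If $a=\lambda^{1/2}$, then \eqref{eq:H} gives $H\le-\lambda/2$ on $[0,\lambda^{-1/4}]$. Thus $U\ge\sqrt{\lambda/2}$ and $|U'|\le U$ there. Suppose the trajectory stayed in the quadrant up to $\lambda^{-1/4}$. Then $U''\ge U/2$ on $[x_2,\lambda^{-1/4}]$, and
\[
 \tfrac12=U(x_2)\ge\sqrt{\lambda/2}\,\cosh\big((\lambda^{-1/4}-x_2)/\sqrt2\big).
\]
This is impossible for small $\lambda$, so the trajectory leaves through $U'=0$.

By connectedness, for some $a$ the trajectory stays in the quadrant up to $x_*$. The corresponding $\varphi$ is a bounded solution of $\Delta\varphi-\lambda^{-2}\varphi+\varphi^5=0$ away from the poles. These singularities are removable. Thus $\varphi$ is smooth on $\mathbb S^2$, and $U'(x_*)=0$.

On $[0,x_1]$ and on $[x_2,x_*]$ we have $U-U^5\ge\frac{15}{16}U$. Integrating \eqref{eq:ode} over these two intervals bounds their contribution to $\int U\cos(\lambda x)\,dx$ by $C(|U'(x_1)|+|U'(x_2)|)\le C$. Hence
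\[
 \int_{\mathbb S^2}\varphi^2=4\pi\int_0^{x_*}U^2\cos(\lambda x)\,dx\le C .
\]
Multiplying \eqref{eq:ode} by $U$ gives $\int_0^{x_*}(U'^2+U^2-U^6)\cos(\lambda x)\,dx=0$. Therefore the energy equals
\[
 4\pi\lambda^{-2}\int_0^{x_*}\Big(\frac{U'^2}2-\frac{U^6}6\Big)\cos(\lambda x)\,dx=\pi\lambda^{-2}\int_0^{x_*}H\cos(\lambda x)\,dx .
\]
The function $H$ is nondecreasing and $H(x_*)\le0$, so $H\le0$ everywhere. By \eqref{eq:gain}, $H\le-c\lambda^2\Lambda$ on $[0,x_1]$. The energy is thus at most $-c\Lambda^2$, which tends to $-\infty$ as $\lambda\to0$.
\end{proof}

\end{document}
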